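\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{\indent Theorem}[section]
\newtheorem{Prop}[Thm]{\indent Proposition}
\newtheorem{Lem}[Thm]{\indent Lemma}
\newtheorem{Cor}[Thm]{\indent Corollary}
\numberwithin{equation}{section}
\newcommand{\Proof}{\textsl{Proof.}\quad}
\newcommand{\QED}{\hfill\textsl{q.e.d.}\par\medskip}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\title{Convex bodies, diagonal theorems and\\
the semicontinuity of the toric $g$-vector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Ishida \cite{I} describes the intersection cohomology of a rational
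fan by a bigraded complex and gives two diagonal theorems for it.
By the first, the cohomology of a complete fan lies on one diagonal.
By the second, the cohomology of the boundary of a rational polyhedral
cone lies on two half diagonals. This is a form of the strong
Lefschetz theorem. He derives both from a decomposition theorem,
according to which the cohomology can only grow under a barycentric
subdivision.

Rationality has since been removed. After McMullen's work on simple
polytopes \cite{Mc}, intersection cohomology was defined for real fans
in \cite{BBFK} and \cite{BL}. Karu \cite{K1} proved the strong
Lefschetz theorem and the Hodge--Riemann relations for all polytopes,
and with them the nonnegativity of Stanley's toric $g$-vector
\cite{St}. Relative versions are in \cite{K2} and \cite{AHL}.
Kalai's inequality $g(P)\geq g(F)g(P/F)$, for a face $F$ of a polytope
$P$, was proved by Braden and MacPherson \cite{BM}; see \cite{Br} for
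irrational $P$. At the opposite extreme, there is a Lefschetz theory
for smooth convex bodies of positive curvature \cite{Ko}, \cite{BKW}.

In this article we prove the two diagonal theorems for \emph{all}
convex bodies and convex cones, with no condition on the boundary.
The proof gives an estimate whose constant depends only on the
dimension. This has a new consequence for polytopes: \emph{the toric
$g$-vector is lower semicontinuous in the Hausdorff metric}.

In \S1 we attach to a convex set $K$ a bigraded complex of square
integrable forms, with cohomology $\HH^{p,q}(K)$. We identify it with
the invariant Dolbeault complexes of two different K\"ahler manifolds.

In \S2 one of these manifolds gives the first diagonal theorem.
The other gives the strong Lefschetz theorem and the Hodge--Riemann
relations. The second diagonal theorem follows.

In \S3 we show that the dimensions of the spaces $\HH^{p,p}(P)$ of a
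polytope $P$ form the toric $h$-vector of its normal fan. So our
groups extend those of Ishida and Karu. Their theorems are not used in
the computation.

In \S4 we prove the semicontinuity theorem. It contains Kalai's
inequality, and the inequality of the decomposition theorem for
projective fans. It also shows that the numbers $g_p$,
$1\leq p\leq r/2$, tend to infinity along any sequence of
$r$-dimensional polytopes which converges to a body with $C^2$
boundary. For simplicial polytopes and $C^1$ boundary this is a
conjecture of Kalai \cite{Ka}, proved by Adiprasito, Nevo and Samper
\cite{ANS}; see also \cite{H}.

Several ingredients are borrowed. The manifold called $Y$ below, and
the idea of studying a convex set through the Lefschetz theorem for
its $L^2$ harmonic forms, are due to Gromov \cite{G1}. The estimate is
that of Donnelly--Fefferman \cite{DF} and Gromov \cite{G2}. The two
manifolds are a semi-flat mirror pair as in \cite{Le}, and their
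potential is the universal barrier of \cite{NN}. The local computation
in \S3 follows the method of Zucker \cite{Z} and Saper \cite{Sa}.

\section*{Notation}

$M$ is a real vector space of dimension $r$ with a Lebesgue measure,
and $N$ is its dual. We write $e_1,\dots,e_r$ for a basis of $M$ and
$x_1,\dots,x_r$ for the coordinates.

A \emph{convex set} is always closed, has interior points and contains
no line. A \emph{convex body} is a compact convex set. A \emph{cone}
is a convex set which is stable under positive scalars; it need not be
polyhedral. Convergence of convex bodies refers to the Hausdorff
metric. Dimensions of vector spaces take values in
$\{0,1,2,\dots,\infty\}$.

\section{The complex of a convex set}

Let $K\subset M$ be a convex set and $\Omega:=\inn K$. For
$x\in\Omega$, the \emph{Hilbert norm} on $M$ is
\[
|v|_x=|v|_{K,x}:=\inf\{1/t\;;\ t>0,\ x\pm tv\in K\}.
\]
The polar set
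$K^x:=\{y\in N\;;\ \lan z-x,y\ran\leq1\text{ for all }z\in K\}$
is a convex body, and $|v|_x=\max_{y\in K^x}|\lan v,y\ran|$. We put
$\varphi(x):=\log\vol K^x$ and denote the Hessian of $\varphi$ by $G$.

\begin{Lem}\label{barrier}
The function $\varphi$ is smooth and has the following properties.

{\rm(1)} $c^{-1}|v|_x^2\leq G_x(v,v)\leq c|v|_x^2$, where $c$ depends
only on $r$.

{\rm(2)} $d\varphi_x(v)^2\leq(r+1)G_x(v,v)$.

{\rm(3)} The Riemannian metric $G$ on $\Omega$ is complete.

{\rm(4)} If convex bodies $K_n$ converge to a convex body $K$, their
metrics converge to $G$ with all derivatives, uniformly on compact
subsets of $\Omega$.
\end{Lem}

\Proof
For $|v|_x<1$, the map $y\mapsto y/(1-\lan v,y\ran)$ takes $K^x$ onto
$K^{x+v}$. Computing its Jacobian, we find
\[
\vol K^{x+v}=\int_{K^x}(1-\lan v,y\ran)^{-r-1}dy .
\]
So $\varphi$ is smooth, and its derivatives at $x$ are polynomials in
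the moments of the uniform probability measure on $K^x$. This gives
(4), because $K^x$ depends continuously on $(K,x)$.

Let $m_i$ be the mean of $\lan v,y\ran^i$ over $K^x$. Then
\[
d\varphi_x(v)=(r+1)m_1,\qquad
G_x(v,v)=(r+1)(r+2)m_2-(r+1)^2m_1^2 .
\]
Since $m_1^2\leq m_2$, we get
$(r+1)m_2\leq G_x(v,v)\leq(r+1)(r+2)m_2$, and (2) follows. Choose
$y_0\in K^x$ with $|\lan v,y_0\ran|=|v|_x$. On the subset
$\frac34y_0+\frac14K^x$ of $K^x$ we have $|\lan v,y\ran|\geq|v|_x/2$.
Hence $4^{-r-1}|v|_x^2\leq m_2\leq|v|_x^2$, which proves (1).

If an affine function $a$ is positive on $\Omega$, then
$|da(v)|\leq a(x)|v|_x$. Along a path from $x_0$ of Hilbert length at
most $l$, we therefore have $e^{-l}a(x_0)\leq a(x)\leq e^la(x_0)$.
The lower bounds keep $x$ in the closed subset
$x_0+(1-e^{-l})(K-x_0)$ of $\Omega$. The two bounds together keep $x$
bounded, since the differentials of the functions $a$ span $N$. This
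proves (3).
\QED

A \emph{$(p,q)$-form} is a $q$-form on $\Omega$ with values in the
fixed vector space $\bigwedge^pM$. The differential $d$ is the usual
one for vector valued forms, taken in the sense of distributions.
The metric $G_x$ gives a norm on $\bigwedge^qN\otimes\bigwedge^pM$,
and we put $\|\alpha\|^2:=\int_\Omega|\alpha|^2dx$. Note that the
measure is the Lebesgue measure, not the Riemannian volume.

Let $L^{p,q}(K)$ be the space of $(p,q)$-forms $\alpha$ with
$\|\alpha\|+\|d\alpha\|<\infty$. We define
\[
\HH^{p,q}(K):=\HH^q(L^{p,\bullet}(K),d).
\]
No closure is taken in this definition. By Lemma~\ref{barrier}\,(1),
the complex is determined by the Hilbert norm.

Forms are multiplied by the rule
$(\alpha\otimes u)(\beta\otimes v):=(\alpha\wedge\beta)\otimes(u\wedge v)$.
The $(1,1)$-form
\[
\omega:=\sum_i dx_i\otimes e_i
\]
is the differential of the position vector $x$, and it has constant
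norm. So it acts on the cohomology.

An $(r,r)$-form is a function, because
$\bigwedge^rN\otimes\bigwedge^rM=\R$, and we can integrate it.
By completeness there are smooth functions $\chi_n$ with compact
support in $\Omega$ such that
\begin{equation}\label{cutoff}
0\leq\chi_n\leq1,\qquad \chi_n\to1\text{ pointwise},\qquad
|d\chi_n|\leq1/n .
\end{equation}
If $\beta\in L^{p,p-1}(K)$ and if $\alpha\in L^{r-p,r-p}(K)$ is closed,
then $\int\chi_n\,(d\beta)\alpha=-\int(d\chi_n)\beta\alpha\to0$.
Hence integration defines a pairing of $\HH^{p,p}(K)$ with
$\HH^{r-p,r-p}(K)$.

We also need the operator $b$ of bidegree $(-1,1)$ given by
\[
b(\alpha\otimes u):=\sum_i(dx_i\wedge\alpha)\otimes\iota_{G(e_i,\cdot)}u ,
\]
where $\iota$ denotes contraction.

\begin{Lem}\label{mirror}
There are complete K\"ahler manifolds $X$ and $Y$ of complex dimension
$r$, each with a holomorphic isometric action of a compact torus, for
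which the following hold.

{\rm(1)} $L^{p,\bullet}(K)\otimes\C$ is the invariant part of the $L^2$
Dolbeault complex of $(r-p,\bullet)$-forms on $X$. The Lefschetz
operator of $X$ is $b$. The K\"ahler form of $X$ is $d\eta$, where
$|\eta|$ is bounded by a constant depending only on $r$.

{\rm(2)} $L^{p,\bullet}(K)\otimes\C$ is the invariant part of the $L^2$
Dolbeault complex of $(p,\bullet)$-forms on $Y$. The Lefschetz operator
of $Y$ is multiplication by $\omega$.

Here norms and operators are identified up to nonzero constant factors
which depend only on $r$ and the bidegree.
\end{Lem}

\Proof
We take the basis $e_i$ to have volume one.

(1) Let $X:=\Omega+\sqrt{-1}\,(M/\Z^r)$, with coordinates $z_j$ of real
part $x_j$ and K\"ahler form
$\sqrt{-1}\sum\varphi_{jk}\,dz_j\wedge d\bar z_k$. This form is $d\eta$
for $\eta=2\sqrt{-1}\sum\varphi_k\,d\bar z_k$, which is bounded as
required by Lemma~\ref{barrier}\,(2). Up to a constant factor, the
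projection to $(\Omega,G)$ is a proper Riemannian submersion. So $X$ is
complete.

An invariant form $\sum f_{IJ}(x)\,d\bar z_J\wedge dz_I$ of type
$(r-p,q)$ is a $q$-form on $\Omega$ with values in $\bigwedge^{r-p}N$,
and $\bar\partial$ becomes $d/2$. We identify $u\in\bigwedge^pM$ with
$u':=\iota_u(dx_1\wedge\dots\wedge dx_r)$. Then
$|u|^2=\det G\cdot|u'|^2$. The volume of $X$ pushes forward to a
constant multiple of $\det G\,dx$, so the $L^2$ norms agree. Exterior
multiplication of $u'$ by a covector corresponds, up to sign, to
contraction of $u$. Hence the Lefschetz operator becomes $b$.

(2) Since $\varphi$ is strictly convex, $x\mapsto y:=d\varphi_x$ is a
diffeomorphism of $\Omega$ onto an open set $\Omega^*\subset N$. The
Legendre transform $\psi(y):=\lan x,y\ran-\varphi(x)$ satisfies
$\psi_j=x_j$ and $(\psi_{jk})=G^{-1}$. In particular $x\mapsto y$ is an
isometry for the two Hessian metrics. Let
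$Y:=\Omega^*+\sqrt{-1}\,(N/\Z^r)$, with coordinates $w_j$ and K\"ahler
form $\sqrt{-1}\sum\psi_{jk}\,dw_j\wedge d\bar w_k$. It is complete for
the same reason as $X$.

We identify $f\,d\bar w_J\wedge dw_I$ with $f\,dy_J\otimes e_I$. This
respects the pointwise norms and the differentials. The volume of $Y$
pushes forward to a constant multiple of $\det G^{-1}dy=dx$. The
K\"ahler form corresponds to $\sum\psi_{jk}\,dy_k\otimes e_j=\omega$.
\QED

\section{The diagonal theorems for a convex set and a cone}

We use two facts on a complete K\"ahler manifold of complex dimension
$r$.

(A) An $L^2$ form is annihilated by the Laplacian if and only if it is
annihilated by $\bar\partial$ and $\bar\partial^*$. Such forms are
smooth and are called harmonic. The Lefschetz operator and its adjoint
are bounded and preserve the harmonic forms
\cite[Chap.~VI, \S6 and Chap.~VIII, \S3]{De}.

(B) Suppose that the K\"ahler form is $d\eta$ with $|\eta|\leq c$. Then
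every harmonic $L^2$ form of total degree different from $r$ is zero.
Moreover, there is $\lambda>0$, depending only on $r$ and $c$, such that
$\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2\geq\lambda\|\alpha\|^2$
for all $\alpha$ in the domains of these operators which are orthogonal
to the harmonic forms \cite[1.4.A]{G2}. Consequently $\bar\partial$ has
closed range, and each $L^2$ Dolbeault class has exactly one harmonic
representative.

Let $d^*$ be the adjoint of $d$ for the norm $\|\cdot\|$ of \S1. Let
$\cH^{p,q}(K)$ be the space of square integrable $(p,q)$-forms which
are annihilated by $d$ and $d^*$. By Lemma~\ref{mirror}, these are the
invariant harmonic forms of $X$, and also those of $Y$.

\begin{Thm}[The first diagonal theorem]\label{first}
Let $K\subset M$ be any convex set. Then
$\HH^{p,q}(K)\simeq\cH^{p,q}(K)$, and
\[
\HH^{p,q}(K)=\{0\}\qquad\text{for }p\neq q .
\]
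There is a constant $\lambda_r>0$, depending only on $r$, such that
\begin{equation}\label{gap}
\|d\alpha\|^2+\|d^*\alpha\|^2\geq\lambda_r\|\alpha\|^2
\end{equation}
for every $(p,q)$-form $\alpha$ in the domains of $d$ and $d^*$ which is
orthogonal to $\cH^{p,q}(K)$.
\end{Thm}

\Proof
We apply (B) to $X$. A $(p,q)$-form has total degree $r-p+q$ on $X$,
and this equals $r$ only if $p=q$. Averaging over the torus is an
orthogonal projection which commutes with $\bar\partial$ and
$\bar\partial^*$. So all the assertions of (B) pass to the invariant
forms.
\QED

For $2p\leq r$, a $(p,p)$-form or a class $\alpha$ is called
\emph{primitive} if $\omega^{r-2p+1}\alpha=0$.

\begin{Thm}[The strong Lefschetz theorem]\label{lefschetz}
Let $K\subset M$ be any convex set and let $2p\leq r$. Then
\[
\omega^{r-2p}:\HH^{p,p}(K)\longrightarrow\HH^{r-p,r-p}(K)
\]
is an isomorphism. Every nonzero primitive class
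$\alpha\in\HH^{p,p}(K)$ satisfies $(-1)^p\int\alpha^2\omega^{r-2p}>0$.
\end{Thm}

\Proof
At each point of $Y$, the $(r-2p)$-th power of the Lefschetz operator
is bijective on forms of type $(p,p)$. Its inverse is a universal
polynomial in that operator and its adjoint. By (A), it is bijective on
the invariant harmonic forms. With Theorem~\ref{first}, this proves the
first assertion. It also follows from (A) that the harmonic
representative $\alpha$ of a primitive class is a primitive form.

By (A) for $X$, the form $b\alpha$ lies in $\cH^{p-1,p+1}(K)=\{0\}$.
Fix a point of $\Omega$ and identify $N$ with $M$ by $G$. Then $b$ is,
up to sign, a root operator for the action of $\mathrm{SL}_2(\R)$ on
$\bigwedge^\bullet(M\otimes\R^2)$. The vector $\alpha$ has weight zero
and is killed by $b$, so it is invariant. The rotation by a right angle
acts on $\bigwedge^pM\otimes\bigwedge^pM$ by exchanging the factors.
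Thus $\alpha$ is symmetric.

In orthonormal coordinates, the assignment
$dx_j\otimes e_k\mapsto\sqrt{-1}\,dw_k\wedge d\bar w_j$ embeds our
algebra of forms of the types $(p,p)$ into that of $\C^r$. It takes
$\omega$ to a K\"ahler form and symmetric forms to real forms. By the
pointwise Hodge--Riemann relations, $(-1)^p\alpha^2\omega^{r-2p}$ is
positive wherever $\alpha\neq0$.
\QED

We put $h_p(K):=\dim\HH^{p,p}(K)$. For $2p\leq r$ we let $g_p(K)$ be the
dimension of the space of primitive classes in $\HH^{p,p}(K)$, and for
$2p>r$ we put $g_p(K):=0$. By Theorem~\ref{lefschetz}, $g_p(K)$ is
always the dimension of $\HH^{p,p}(K)/\omega\HH^{p-1,p-1}(K)$.

Now let $r\geq1$ and let $C\subset M$ be a cone. Choose $\xi\in N$ which
is positive on $C\setminus\{0\}$. The section $K:=C\cap\{\xi=1\}$ is a
convex body of dimension $r-1$. Let $E^{p,q}(C)$ be the space of
$q$-forms on $\inn K$ with values in $\bigwedge^pM$ which are square
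integrable together with their differentials. Here tangent vectors are
measured by the metric of $K$ and the values by the metric of $C$, and
we use the Lebesgue measure of $K$.

Let $x\in\inn K$, $v\in\ker\xi$ and $s\in\R$. By definition,
$|v|_{C,x}=|v|_{K,x}$ and $|x|_{C,x}=1$. Applying $\xi$ shows that
$|v+sx|_{C,x}\geq|s|$. Hence
\begin{equation}\label{split}
\max\{|s|,\tfrac12|v|_{K,x}\}\leq|v+sx|_{C,x}\leq|s|+|v|_{K,x}.
\end{equation}
We also have
\begin{equation}\label{scale}
|\cdot|_{C,tx}=t^{-1}|\cdot|_{C,x}\qquad(t>0).
\end{equation}
By (\ref{split}), the Hilbert norm of $K$ is equivalent to the quotient
norm on $M/\R x$. The central projection from $K$ to another section
rescales points by factors which are bounded above and below, and its
Jacobian is bounded above and below as well. By (\ref{scale}), it
identifies the two complexes. So $E^{p,\bullet}(C)$ does not depend on
$\xi$.

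\begin{Thm}[The second diagonal theorem]\label{second}
Let $C$ be any cone of dimension $r\geq1$. Then
\[
\HH^q(E^{p,\bullet}(C))=\{0\}
\]
except possibly when $q=p$ and $p<r/2$, or when $q=p-1$ and $p>r/2$.
For $q=p$, the dimension of this space is $g_p(K)$.
\end{Thm}

\Proof
A form with values in $\bigwedge^pM$ is uniquely written as
$\alpha=\alpha_0+x\alpha_1$, where $\alpha_0$ is a $(p,q)$-form and
$\alpha_1$ is a $(p-1,q)$-form of $K$. We have
\[
d\alpha=(d\alpha_0+\omega\alpha_1)+x\,d\alpha_1 .
\]
By (\ref{split}) and the boundedness of $\omega$, this gives an exact
sequence
\[
0\to L^{p,\bullet}(K)\to E^{p,\bullet}(C)\to L^{p-1,\bullet}(K)\to0
\]
whose connecting map is $\omega$. By Theorem~\ref{first}, the cohomology
of the middle term consists of the kernel of
$\omega:\HH^{p-1,p-1}(K)\to\HH^{p,p}(K)$ in degree $p-1$ and its
cokernel in degree $p$. Since $\dim K=r-1$, Theorem~\ref{lefschetz}
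shows that this map is injective for $p\leq r/2$ and surjective for
$p\geq r/2$.
\QED

Two convex bodies are \emph{projectively equivalent} if they are
sections of linearly isomorphic cones. The last assertion of the
theorem has the following consequence.

\begin{Cor}\label{projective}
Projectively equivalent convex bodies have the same numbers $g_p$.
\end{Cor}

\section{The complex of a polytope}

We begin with a lemma on cylinders. Let $W$ be a Riemannian manifold
with a smooth positive measure. Suppose that a finite dimensional
vector space is given, with a Euclidean norm depending smoothly on the
point of $W$. We write $\HH^\bullet(W)$ for the cohomology of the forms
with values in this space which are square integrable together with
their differentials. For an open interval $I$ and $\mu\in\R$, we give
$I\times W$ the product metric, the same norms on the values, and the
product of $e^{-\mu s}ds$ with the measure of $W$.

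\begin{Lem}\label{cylinder}
{\rm(1)} If $I$ is bounded, or if $I=(a,\infty)$ and $\mu>0$, then the
pull-back $\HH^\bullet(W)\to\HH^\bullet(I\times W)$ is an isomorphism.

{\rm(2)} If $I=(a,\infty)$ and $\mu<0$, then
$\HH^\bullet(I\times W)=\{0\}$.

{\rm(3)} If $I=(a,\infty)$, $\mu=0$ and $\HH^\bullet(W)=\{0\}$, then
$\HH^\bullet(I\times W)=\{0\}$.
\end{Lem}

\Proof
Write $\alpha=\alpha'(s)+ds\wedge\alpha''(s)$. For a smooth function
$\rho\geq0$ with compact support in $I$ and integral one, put
\[
A_\rho\alpha:=\int\rho(u)\alpha'(u)\,du,\qquad
(T_\rho\alpha)(s):=\int\rho(u)\int_u^s\alpha''(v)\,dv\,du .
\]
Then $A_\rho$ commutes with $d$ and is a left inverse of the pull-back.
Moreover
\begin{equation}\label{homotopy}
dT_\rho\alpha+T_\rho d\alpha=\alpha-A_\rho\alpha .
\end{equation}
This is the usual formula for smooth forms. By local smoothing, it
extends to forms which are locally $L^2$ together with their
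differentials.

In case (1), the pull-back and $A_\rho$ are bounded. So is $T_\rho$.
On a bounded interval this follows from the Cauchy--Schwarz inequality,
and on the half line from Hardy's inequality
\[
\int_a^\infty\Big|\int_a^sf\Big|^2e^{-\mu s}ds\leq
\frac4{\mu^2}\int_a^\infty|f|^2e^{-\mu s}ds .
\]
This proves (1).

For $\mu<0$, the same inequality holds with $\int_s^\infty f$ in place
of $\int_a^sf$. So $(T\alpha)(s):=-\int_s^\infty\alpha''$ is a bounded
operator. If we translate $\rho$ to infinity, then $A_\rho\alpha\to0$
and $T_\rho\alpha\to T\alpha$ locally in $L^2$. Hence (\ref{homotopy})
gives $dT+Td=1$, which proves (2).

For (3), let $\alpha$ be closed, and now take $\rho$ supported in
$(0,1)$. The form $\int\rho(u)\alpha(s+u)\,du$ differs from $\alpha$ by
the differential of the $L^2$ form
$\int\rho(u)\int_s^{s+u}\alpha''(v)\,dv\,du$. So we may assume that
$\alpha'$ and $\alpha''$ are smooth functions of $s$ with values in
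$L^2(W)$, and that $\partial_s\alpha'$ is square integrable. Closedness
means that $d_W\alpha'=0$ and $d_W\alpha''=\partial_s\alpha'$.
Since $\HH^\bullet(W)=\{0\}$, the closed graph theorem gives a bounded
right inverse $R$ of $d_W$ on the closed $L^2$ forms of $W$. The form
$\beta:=\alpha''-R\,\partial_s\alpha'$ is $d_W$-closed, and
$\alpha=d(R\alpha'-ds\wedge R\beta)$.
\QED

Let $P\subset M$ be a polytope of dimension $r$, and let $F$ be a
nonempty face of dimension $f$. Choose a splitting $M=M'\oplus M''$
with $M'$ parallel to $F$. Near the relative interior of $F$, the
polytope coincides with a translate of $M'\times C$, where
$C\subset M''$ is a polyhedral cone. We denote a section of $C$ by
$P/F$. For $F=P$ it is empty, and we put $g_0(\emptyset):=1$ and
$g_q(\emptyset):=0$ for $q>0$.

We define a sheaf $\cL^{p,q}$ on the compact space $P$. Its sections
over an open set $U$ are the $(p,q)$-forms $\alpha$ on $U\cap\inn P$
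such that $\alpha$ and $d\alpha$ are square integrable near every point
of $U$.

\begin{Lem}\label{stalk}
The $q$-th cohomology sheaf of $\cL^{p,\bullet}$ is constant on the
relative interior of $F$. Its rank is $\binom f{p-q}g_q(P/F)$.
\end{Lem}

\Proof
If $P$ is given by affine inequalities $a_i\geq0$, then
$|v|_{P,x}=\max_i|da_i(v)|/a_i(x)$. Near a point in the relative
interior of $F$, the norm $|v'+v''|_{P,x}$ is therefore uniformly
equivalent to $|v'|+|v''|_{C,x''}$, where $|v'|$ is a fixed Euclidean
norm on $M'$.

If $F=P$, we apply Lemma~\ref{cylinder}\,(1) repeatedly to small boxes
and obtain the assertion. Assume that $m:=r-f>0$. The point has a basis
of neighborhoods which meet $\inn P$ in the sets
\[
D\times\{e^{-s}x\;;\ s>a,\ x\in\inn(P/F)\},
\]
where $D\subset M'$ is a box. On such a set, the $L^2$ complex splits
according to
$\bigwedge^pM=\bigoplus_j\bigwedge^{p-j}M'\otimes\bigwedge^jM''$.
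The box can be removed by Lemma~\ref{cylinder}\,(1).

By (\ref{split}) and (\ref{scale}), the metric on the second factor is
equivalent to the product metric of $(a,\infty)\times\inn(P/F)$. The
norm on $\bigwedge^jM''$ at $e^{-s}x$ is equivalent to $e^{js}$ times
the norm at $x$, and the measure is a constant multiple of
$e^{-ms}ds\,dx$. So we are in the situation of Lemma~\ref{cylinder},
with $\mu=m-2j$ and with $E^{j,\bullet}(C)$ as the complex of $W$.

If $2j>m$, the cohomology is zero by (2). If $2j=m$, then
$E^{j,\bullet}(C)$ is acyclic by Theorem~\ref{second}, and the
cohomology is zero by (3). If $2j<m$, then (1) and
Theorem~\ref{second} show that the cohomology lies in degree $j$ and has
dimension $g_j(P/F)$. This gives the rank.

The representatives so obtained are pull-backs of forms on $P/F$,
multiplied by constant elements of $\bigwedge^{p-j}M'$. They depend
neither on the neighborhood nor on the point. Hence they give a basis
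of every stalk along the relative interior of $F$.
\QED

Stanley's polynomials are defined recursively as follows. We put
$g(\emptyset;t):=1$ and
\begin{equation}\label{stanley}
h(P;t):=\sum_{F\neq\emptyset}g(P/F;t)\,(t-1)^{\dim F},
\end{equation}
and $g(P;t)$ is the part of $(1-t)h(P;t)$ of degree at most
$\frac12\dim P$. These are the polynomials of the normal fan of $P$. In
the convention of \cite{St}, they are the toric $h$- and
$g$-polynomials of the polar polytope.

\begin{Thm}\label{polytope}
For every polytope $P$, rational or not,
\[
\sum_ph_p(P)t^p=h(P;t),\qquad\sum_pg_p(P)t^p=g(P;t).
\]
\end{Thm}

\Proof
We use induction on $r$, the case of a point being clear. Since $P$ is
bounded, its Hilbert norm dominates a Euclidean norm. So every smooth
function on $M$ has a differential of bounded norm on $\inn P$, and the
sheaves $\cL^{p,q}$ are fine. Their global sections are $L^{p,q}(P)$.
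Thus $\HH^{p,\bullet}(P)$ is the hypercohomology of $\cL^{p,\bullet}$.

The ranks in Lemma~\ref{stalk} are finite by induction. The Euler
characteristic with compact supports is additive over the open faces,
and it equals $(-1)^f$ for an open face of dimension $f$. By
Theorem~\ref{first}, we get
\[
(-1)^ph_p(P)=\sum_{F\neq\emptyset}\sum_q(-1)^{\dim F+q}
\binom{\dim F}{p-q}g_q(P/F).
\]
This is the recursion (\ref{stanley}). Finally,
$g_p(P)=h_p(P)-h_{p-1}(P)$ for $2p\leq r$ by Theorem~\ref{lefschetz}.
\QED

We compare this with the earlier results. By \cite{K1}, the coefficients
of $h(P;t)$ are the Betti numbers of the intersection cohomology of the
normal fan $\Delta$ of $P$. So that cohomology is isomorphic to
$\bigoplus_p\HH^{p,p}(P)$, as a graded space with a Lefschetz operator.
In the notation of \cite{I}, the space $\HH^{p,q}(P)$ corresponds to
$\HH^q(\Gamma(\mathrm{ic}(\Delta))^\bullet)_{p-r}$. If $\pi$ is the dual
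of a rational polyhedral cone $C$, then $\HH^q(E^{p,\bullet}(C))$
corresponds to
$\HH^q(\Gamma(\mathrm{ic}(F(\pi)\setminus\{\pi\}))^\bullet)_{p-r}$.
The two half diagonals of Theorem~\ref{second} are then exactly those
of \cite[Thm.~4.3]{I}.

We have compared dimensions only and do not construct a canonical
isomorphism. Complete fans which are not normal fans are outside our
setting. On the other hand, Theorem~\ref{polytope} proves the
nonnegativity of $g(P;t)$ independently of \cite{K1}.

\section{The semicontinuity theorem}

\begin{Thm}[The semicontinuity theorem]\label{semi}
Let $K_n$ be convex bodies in $M$ which converge to a convex body $K$.
Then, for every $p$,
\[
h_p(K)\leq\liminf_{n\to\infty}h_p(K_n),\qquad
g_p(K)\leq\liminf_{n\to\infty}g_p(K_n).
\]
\end{Thm}

\Proof
We prove the second inequality, for $2p\leq r$. For the first, omit the
word ``primitive''.

Let $U$ be a finite dimensional space of primitive forms in
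$\cH^{p,p}(K)$, and let $\chi$ be one of the functions (\ref{cutoff}).
For $\alpha\in U$, both $\|d(\chi\alpha)\|$ and $\|d^*(\chi\alpha)\|$
are at most $\sup|d\chi|\cdot\|\alpha\|$. So we can choose $\chi$ such
that $U':=\chi U$ has the same dimension as $U$ and
\begin{equation}\label{small}
\|d\beta\|^2+\|d^*\beta\|^2<\lambda_r\|\beta\|^2
\qquad\text{for all }\beta\in U'\setminus\{0\}.
\end{equation}
The elements of $U'$ are smooth primitive forms supported in a fixed
compact subset of $\inn K$. For large $n$, this subset lies in
$\inn K_n$.

The operator $d$, the form $\omega$ and the measure do not depend on the
convex body. In particular, the elements of $U'$ are also primitive
forms of $K_n$. The pointwise norms and the coefficients of $d^*$ depend
continuously on the metric and its first derivatives. By
Lemma~\ref{barrier}\,(4) and the compactness of the unit sphere of $U'$,
the inequality (\ref{small}) remains true for the metric of $K_n$ when
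$n$ is large.

The constant $\lambda_r$ in (\ref{gap}) is the same for all $K_n$. Hence
no nonzero element of $U'$ is orthogonal to $\cH^{p,p}(K_n)$, and the
orthogonal projection $U'\to\cH^{p,p}(K_n)$ is injective. The projection
to the harmonic forms commutes with $\omega$, because $\omega$ and its
adjoint preserve them. So the image consists of primitive forms, and
$g_p(K_n)\geq\dim U$.
\QED

With Theorem~\ref{polytope}, we obtain a statement on face lattices.

\begin{Cor}\label{near}
For every polytope $P\subset M$ of dimension $r$, there is
$\varepsilon>0$ such that every polytope $Q\subset M$ within Hausdorff
distance $\varepsilon$ of $P$ satisfies
\[
h(Q;t)\geq h(P;t),\qquad g(Q;t)\geq g(P;t)
\]
coefficient by coefficient.
\end{Cor}

The number of faces of $Q$ is not bounded here, and no map between the
two face lattices is assumed. Since polarity is continuous, the
corollary also holds in the convention of \cite{St}.

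Two special cases are known. Suppose first that the normal fan of a
polytope $P'$ subdivides that of $P$. Then $P+\varepsilon P'$ has the
normal fan of $P'$ and converges to $P$. So $h(P';t)\geq h(P;t)$, which
is the inequality of the decomposition theorem \cite[Thm.~2.8]{I} for
these fans, and $g(P';t)\geq g(P;t)$, which also follows from \cite{K2}.

Next let $F$ be a proper nonempty face of $P$. In the cone over $P$, we
fix the linear span of $F$ and dilate a complementary subspace by
factors tending to infinity. This gives polytopes which are projectively
equivalent to $P$ and converge to the join of $F$ and $P/F$. The
$g$-polynomial of a join is the product of those of its factors. Hence
$g(P;t)\geq g(F;t)g(P/F;t)$, which is the theorem of \cite{BM} and
\cite{Br}. The idea of reading this inequality as an instance of
semicontinuity goes back, we believe, to Kalai.

To apply the theorem to limits which are not polytopes, we compute the
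case of a ball. The forms in the proof are suggested by the highest
weight vectors in the theory of smooth valuations (cf.\ \cite{Ko}).

\begin{Prop}\label{ball}
Let $B\subset M$ be a Euclidean ball. Then $g_p(B)=\infty$ for
$1\leq p\leq r/2$.
\end{Prop}

\Proof
Let $B$ be the unit ball and $S$ its boundary. We use complex
coefficients, extend the Euclidean product bilinearly, and write
$v^\flat:=\lan v,\cdot\ran$. By Theorem~\ref{lefschetz}, it is enough to
show that $\omega$ has an infinite dimensional kernel on
$\HH^{r-p,r-p}(B)$.

Put $\delta:=1-|x|$ and $\varrho(x):=x/|x|$. Near $S$, the Hilbert norm
is equivalent to $\delta^{-1/2}|v'|+\delta^{-1}|v''|$, where $v'$ and
$v''$ are the components of $v$ orthogonal and parallel to $x$. We call
a smooth $j$-form $\sigma$ on $S$ \emph{tangential} if its value at each
$x$ lies in $\bigwedge^j(x^\perp)$. For such a form, both
$\varrho^*\sigma$ and $\delta\,\varrho^*(x\sigma)$ have bounded norm
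near $S$.

We first construct tangential forms of degree $r-p$ with
\begin{equation}\label{stress}
d\sigma=0,\qquad\omega\sigma=0\qquad\text{on }S .
\end{equation}
Since $2p\leq r$, there is a subspace $V\subset M\otimes\C$ of dimension
$p$ with $V\subset V^\perp$. Let $Z$ generate $\bigwedge^{r-p}V^\perp$,
and let $\Theta$ be the constant form $Z^\flat\otimes Z$. Choose a basis
$a_i$ of $M\otimes\C$ which begins with a basis of $V^\perp$, and let
$a_i^*$ be the dual basis. Then $\omega=\sum a_i^\flat\otimes a_i^*$.
For every $i$, one of $a_i$ and $a_i^*$ lies in $V^\perp$. Hence
$\omega\Theta=0$. Let $\iota$ be the contraction of the values with
$x^\flat$. Applying it to this equation, we find
\[
\omega\,\iota\Theta=\tfrac12\,d(|x|^2)\,\Theta ,
\]
which vanishes on $S$.

Fix $0\neq\zeta\in V$, and let $\phi$ be a polynomial in
$\lan\zeta,x\ran$. On $S$ we put
\[
\sigma_\phi:=\phi\cdot(\Theta-x\,\iota\Theta)=\phi\cdot Z_x^\flat\otimes Z_x ,
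\]
where $Z_x$ is the orthogonal projection of $Z$ to
$\bigwedge^{r-p}(x^\perp)$. This form is tangential. Both $\phi$ and
$\iota Z$ depend only on the functions $\lan a,x\ran$ with
$a\in V^\perp$, whose differentials annihilate $Z^\flat$. Thus
$d\sigma_\phi=-\phi\,\omega\,\iota\Theta=0$ and
$\omega\sigma_\phi=\phi\,x\,\omega\,\iota\Theta=0$ on $S$. This is
(\ref{stress}).

Next we extend these forms to $B$. The de Rham cohomology of $S$ is
finite dimensional. So there is an infinite dimensional space $\Phi$ of
polynomials $\phi$ such that $\sigma_\phi=d\tau_\phi$, with $\tau_\phi$
depending linearly on $\phi$. Let $\chi$ be a smooth function which is
$0$ near the origin and $1$ near $S$, and put
$w_\phi:=d(\chi\varrho^*\tau_\phi)$. This is a closed form of bounded
norm, equal to $\varrho^*\sigma_\phi$ near $S$.

By (\ref{stress}), $x\sigma_\phi$ is closed on $S$. Near $S$ we
therefore have
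\[
\omega w_\phi=d\big(|x|\,\varrho^*(x\sigma_\phi)\big)
=-d\big(\delta\,\varrho^*(x\sigma_\phi)\big).
\]
It follows that $\omega w_\phi$ is cohomologous, in the $L^2$ complex,
to a closed form with compact support in $\inn B$. The classes of such
forms span a finite dimensional space. So $\omega[w_\phi]=0$ for all
$\phi$ in a subspace of finite codimension in $\Phi$.

It remains to show that $[w_\phi]=0$ implies $\phi=0$. Let
$f_1,\dots,f_p$ be smooth functions on $M\setminus\{0\}$ which are
positively homogeneous of degree one. Each $d\nabla f_i$ is the
pull-back by $\varrho$ of a tangential form. So
$u:=\prod_id(\chi\nabla f_i)$ is closed and has bounded norm. If
$[w_\phi]=0$, Stokes' theorem gives
\[
0=\int_Bu\,w_\phi=\pm\int_Sf_1\,x\,(d\nabla f_2)\cdots(d\nabla f_p)\,\sigma_\phi .
\]
Here only the normal component $f_1x$ of $\nabla f_1$ contributes, since
the product of the other factors has values in
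$\bigwedge^{r-1}(x^\perp)$. As $f_1$ is arbitrary, that product vanishes
at every point $x\in S$.

Take $x\in S$ with $\lan\zeta,x\ran\neq0$. Then $x\notin V^\perp$, so
$Z_x\neq0$. There are real vectors $v_2,\dots,v_p\in x^\perp$ with
$Z':=v_2\wedge\dots\wedge v_p\wedge Z_x\neq0$. For
$f_i(z):=\lan v_i,z\ran^2/(2|z|)$, we have
$d\nabla f_i=v_i^\flat\otimes v_i$ at $x$. The product at $x$ is then
$\phi(x)\,Z'^{\,\flat}\otimes Z'$, so $\phi(x)=0$. The function
$\lan\zeta,x\ran$ takes infinitely many values on $S$. Hence $\phi=0$.
\QED

We call a boundary point of a convex body \emph{round} if, in suitable
affine coordinates $(x',x_r)$ centered at it, the body is locally given
by $x_r\geq|x'|^2+o(|x'|^2)$. A body with $C^2$ boundary has a round
point, for example a point at maximal Euclidean distance from the
origin.

\begin{Cor}\label{kalai}
Let $K\subset M$ be a convex body with a round point, and let
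$1\leq p\leq r/2$. Then $g_p(K)=\infty$. If polytopes $P_n$ converge to
$K$, then the toric numbers $g_p$ of $P_n$, and those of the polar
polytopes, tend to infinity.
\end{Cor}

\Proof
As $t\to\infty$, the images of $K$ under $(x',x_r)\mapsto(tx',t^2x_r)$
converge on bounded sets to the paraboloid $x_r\geq|x'|^2$. The
projective map
\[
(x',x_r)\longmapsto(2x',x_r-1)/(x_r+1)
\]
takes this paraboloid to $B$ minus a point. Let $\Psi_t$ be the
composite of the two maps. It is defined near $K$, because
$K\subset\{x_r\geq0\}$. The convex bodies $\Psi_t(K)$ lie in
$\{x_r<1\}$ and converge to $B$ on compact subsets of this half space.
By convexity, they converge to $B$ in the Hausdorff metric. Now
$g_p(K)=\infty$ follows from Corollary~\ref{projective},
Theorem~\ref{semi} and Proposition~\ref{ball}.

Suppose that $g_p$ is bounded along a subsequence of the $P_n$, or of
their polars. For $t=1,2,\dots$ we choose $n(t)$ in this subsequence so
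large that $\Psi_t(P_{n(t)})\to B$. The polars of these polytopes also
converge to $B$. Since $g_p$ depends only on the face lattice, this
contradicts Theorem~\ref{semi} and Proposition~\ref{ball}.
\QED

The corollary allows arbitrary polytopes, while the theorem of
\cite{ANS} concerns simplicial ones. That theorem needs only a $C^1$
boundary, however, and $C^1$ bodies without a round point are not
covered here.

\end{document}
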